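\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Disc}{Disc}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Eigenvalue problem of quantum mirror curves at $\hbar=2\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Hill-type formula for the quantized mirror curve of a toric Calabi--Yau threefold at $\hbar=2\pi$. It expresses the spectral determinant as a Riemann theta function of the classical curve times an explicit factor. This establishes the maximally supersymmetric case of the conjecture of Grassi--Hatsuda--Mari\~no and Codesido--Grassi--Mari\~no, with the free energies written in terms of periods, for every Newton polygon and in every genus. We deduce a trace formula and the exact quantization condition for local $\mathbb P^2$.
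\end{abstract}

\noindent{\bf AMS Subject Classification:} 39A70, 47B10, 14H42, 14J33

\medskip
\noindent{\bf Key Words.} Hill-type formula, trace formula, mirror curves, theta functions

\section{Introduction}

This paper is about the eigenvalue problem for the difference equation
\begin{equation}\label{eq}
\sum_{m\in\Delta\cap\Z^2}c_mW(m)\psi=0,\qquad W(v)=e^{v_1x+v_2p},\quad p=-i\hbar\frac{d}{dx},\quad \hbar=2\pi,
\end{equation}
in $L^2(\R)$. Here $\Delta$ is a convex lattice polygon with interior lattice points $m^1=0,m^2,\dots,m^g$, $g\ge1$. The interior coefficients $\kappa_j=c_{m^j}\in\C$ are the spectral parameters. The boundary coefficients are fixed and nonnegative, and they are positive at the vertices. For an edge with lattice points $m,m+e,\dots,m+le$ in counterclockwise order, write
\begin{equation}\label{edge}
\sum_{k=0}^lc_{m+ke}z^k=c_{m+le}\prod_i(z+w_i).
\end{equation}
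We assume that the $w_i$ belonging to one edge are distinct.

Let $Q_\kappa(\psi,\phi)=\sum c_m\langle W(m/2)\psi,W(m/2)\phi\rangle$. Let $\cD$ be the intersection of the domains of $W(m/2)$ over the vertices $m$, with the inner product $Q_0$. The form $\|W(m^j/2)\psi\|^2$ is represented on $\cD$ by a trace class operator $K_j$ (Lemma \ref{op}), and the spectral determinant is
$$\Xi(\kappa)=\det(I+\kappa_1K_1+\dots+\kappa_gK_g).$$
For $g=1$ this is $\prod_n(1+\kappa/\lambda_n)$, where $\lambda_n$ are the eigenvalues of the operator defined by $Q_0$.

Equation (\ref{eq}) quantizes the mirror curve of the toric Calabi--Yau threefold with toric diagram $\Delta$. Grassi, Hatsuda and Mari\~no \cite{GHM} for $g=1$, and Codesido, Grassi and Mari\~no \cite{CGM} in general, conjectured an exact expression for $\Xi$ in terms of topological string free energies. This is known as the TS/ST correspondence. At $\hbar=2\pi$, the maximally supersymmetric case, only the free energies of genus zero and one remain, and the prediction is a closed formula.

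The trace class property was proved for many curves by Kashaev and Mari\~no \cite{KM} and by Laptev, Schimmer and Takhtajan \cite{LST}. Eigenfunctions at $\hbar=2\pi$ were found in examples by Mari\~no and Zakany \cite{MZ} and by Kashaev and Sergeev \cite{KS}. The closest earlier work is that of Doran, Kerr and Sinha Babu \cite{DKS}. They recast the case $\hbar=2\pi$ in terms of regulators, and showed in genus one that solutions of the predicted quantization condition are eigenvalues. A four-dimensional scaling limit of the conjecture is treated in \cite{BGT}. We know of no earlier proof of the determinant formula itself.

Our method is the one by which Hu and Wang \cite{HW} obtained a Hill-type formula for Sturm--Liouville systems with separated boundary conditions. They compare the Fredholm determinant with a finite determinant that detects the same kernel. The two have equal orders of vanishing and subexponential growth, so they are proportional. For (\ref{eq}), a boundary condition is imposed at each puncture of the mirror curve, and the finite determinant is a theta function.

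Some notation is needed for the statement. The group $SL_2(\Z)$ acts on (\ref{eq}) by unitary conjugation, so we may assume that no edge of $\Delta$ is horizontal. Put $X=e^x$, $Y=e^y$ and
$$P=\sum_m(-1)^{m_1m_2}c_mX^{m_1}Y^{m_2},\qquad C^\circ=\{P=0\}\subset(\C^*)^2,\qquad \omega=\frac{dx}{\partial_yP}.$$
The closure $C$ of $C^\circ$ in the toric surface of $\Delta$ adds smooth points $p_1,\dots,p_r$, one for each $w_i$. The curve $C$ is singular exactly when the discriminant $\Disc$ of $P$ vanishes; this is an irreducible polynomial in the $c_m$ \cite{GKZ}. Since $w_i\notin(-\infty,0]$, we can define the masses $\xi_i=-\Log w_i$ with the principal logarithm. By (\ref{edge}), their sum telescopes to $0$.

Let $\cL$ be the Heisenberg line bundle on $(\C^*)^2$, see \cite{De}. Its sections and its connection are given by
$$f(x,y+2\pi i)=f(x,y),\qquad f(x-2\pi i,y)=e^yf(x,y),\qquad \nabla=d+\frac{x\,dy}{2\pi i}.$$
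Suppose that $C$ is smooth, hence of genus $g$. Choose cycles $A_j,B_j$ on $C^\circ$ that form a symplectic basis of $H_1(C,\Z)$. Let $S$ be the square root of the canonical bundle that has characteristic zero in this basis. Declaring $\sqrt\omega$ flat gives a connection on $S|_{C^\circ}$ with holonomy $\pm1$.

Let $e^{a_j},e^{b_j}$ be the holonomies of $\cL\otimes S^{-1}$ along $A_j,B_j$. Thus $a_j,b_j$ are the usual periods of the mirror curve, with definite additive constants. We shall see that $t=(a_1,\dots,a_g,\xi_1,\dots,\xi_{r-1})$ are local coordinates on the space of coefficients modulo scaling, and that there is a prepotential $F(t)$ with $\partial F/\partial a_j=b_j/2\pi i$. Using subscripts on $F$ for derivatives in $t$, set
$$\Phi=F-\sum_kt_kF_k+\frac12\sum_{k,l}t_kt_lF_{kl},\qquad z_j=F_j-\sum_kt_kF_{jk},\qquad \tau_{jj'}=2\pi iF_{jj'},$$
where $j,j'\le g$. Finally, $\theta(z,\tau)=\sum_{n\in\Z^g}e^{\pi in\cdot\tau n+2\pi in\cdot z}$.

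\begin{thm}\label{main}
Near every $\kappa$ for which $C$ is smooth,
\begin{equation}\label{hill}
\Xi(\kappa)=e^{A}\,\Disc^{-1/8}\,\det\Big(\frac{\partial a}{\partial\kappa}\Big)^{-1/2}e^{\Phi}\,\theta(z,\tau),
\end{equation}
where $A$ does not depend on $\kappa$.
\end{thm}

\begin{rem}
The free energies, in their B-model form, are
$$\mathcal F_0=4\pi^2F,\qquad \mathcal F_1=-\tfrac12\log\det\frac{\partial a}{\partial\kappa}-\tfrac1{12}\log\Disc,\qquad \mathcal F_1^{NS}=-\tfrac1{24}\log\Disc,$$
and the signs in $P$ account for the B-field. With these expressions, (\ref{hill}) is the prediction of \cite{GHM,CGM} at $\hbar=2\pi$. Their identification with generating functions of curve counts is local mirror symmetry, which we neither use nor prove. The constant $e^A$ is determined by $\Xi(0)=1$, and we do not evaluate it. Other values of $\hbar$ are not treated here.
\end{rem}

As in \cite{HW}, the Hill-type formula leads to a trace formula. Let $T$ be the second order Taylor polynomial of $F$ at $t$, and let $\Gamma=2\pi i\Z^g\times\{0\}$. Expanding $T$ gives
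\begin{equation}\label{T}
e^\Phi\theta(z,\tau)=\sum_{\gamma\in\Gamma}e^{T(\gamma)} .
\end{equation}

\begin{thm}\label{trace}
Suppose that $C$ is smooth and $\Xi(\kappa)\ne0$. Put $R_j=(I+\sum\kappa_lK_l)^{-1}K_j$. Then
$$\Tr R_j=\frac12\sum_{k,l}\frac{\partial F_{kl}}{\partial\kappa_j}\,
\frac{\sum_\gamma(\gamma_k-t_k)(\gamma_l-t_l)e^{T(\gamma)}}{\sum_\gamma e^{T(\gamma)}}
+\frac{\partial(\mathcal F_1+\mathcal F_1^{NS})}{\partial\kappa_j},$$
and $\Tr R_j^{\,n+1}=\frac{(-1)^n}{n!}\partial_{\kappa_j}^n\Tr R_j$ for all $n\ge1$.
\end{thm}

The conjecture is usually written as a sum over shifts of the chemical potentials $\mu_j=\log\kappa_j$ at large radius. To describe that region, take a concave piecewise affine function $\varphi$ on $\Delta$ whose domains of linearity are lattice triangles of area $1/2$. Let $|c_m|=e^{R\varphi(m)+O(1)}$ with $R$ large.

\begin{cor}\label{large}
In this region the cycles can be chosen so that $a_j=\mu_j-\log c_{m}+o(1)$, where $m$ is a neighbour of $m^j$ in the triangulation. For this choice,
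$$\Xi(\kappa)=\sum_{n\in\Z^g}e^{J(\mu+2\pi in)},\qquad J=A+\Phi+\mathcal F_1+\mathcal F_1^{NS}.$$
\end{cor}

For example, the operator $e^x+e^p+e^{-x-p}$ of local $\mathbb P^2$ has simple spectrum, and its eigenvalues are precisely the numbers $e^E>3$ with
\begin{equation}\label{quant}
J(E+\pi i)-J(E-\pi i)\in\pi i+2\pi i\Z .
\end{equation}

Section 2 contains the proof of Theorem \ref{main}, and Section 3 that of Theorem \ref{trace}. Corollary \ref{large} and (\ref{quant}) are proved in Section 4.

\section{Hill-type formula for quantum mirror curves}

The proof rests on the following form of Hadamard's theorem \cite[Lemma 3.6]{Si}.

\begin{lem}\label{had}
Let $f$ be entire, with $f(0)\neq0$ and with zeros $s_n$ repeated by multiplicity. Suppose that $\sum|s_n|^{-1}<\infty$ and that $|f(s)|\le C_\epsilon e^{\epsilon|s|}$ for every $\epsilon>0$. Then $f(s)=f(0)\prod(1-s/s_n)$.
\end{lem}

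We begin with the left side of (\ref{hill}). For $v\in\R^2$,
$$W(v)\psi(x)=e^{v_1x-\pi iv_1v_2}\psi(x-2\pi iv_2).$$
If $v_2\ne0$, then $W(v)$ is conjugate to $e^{v_2p}$ by multiplication with $e^{iv_1x^2/4\pi v_2}$. By the Paley--Wiener theorem, its domain consists of those $\psi$ that continue holomorphically to the corresponding strip with
\begin{equation}\label{dom}
\sup_{0\le s<1}\|e^{sv_1x}\psi(x-2\pi isv_2)\|<\infty .
\end{equation}
We write $\ker Q_\kappa$ for the kernel of $I+\sum\kappa_jK_j$.

\begin{lem}\label{op}
(i) The space $\cD$ lies in the domain of $W(v)$ for all $v\in\Delta/2$, and each $K_j$ is trace class. The entire functions with Gaussian decay in every horizontal strip are dense in $\cD$.

(ii) Let $s=\kappa_j$ vary, with the other $\kappa_l$ fixed and real. Then the zeros of $\Xi$ are real, the order of each is $\dim\ker Q_\kappa$, and $s\mapsto\Xi(s+i)$ satisfies the hypotheses of Lemma \ref{had}.
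\end{lem}

\begin{proof}
(i) As in \cite{LST}, we use the normalized Gaussian coherent states $\phi_q$, $q\in\R^2$. They satisfy
$$\int e^{v\cdot q}|\langle\psi,\phi_q\rangle|^2\frac{dq}{4\pi^2}=e^{\pi|v|^2/2}\|W(v/2)\psi\|^2,\qquad \|W(v/2)\phi_q\|^2=e^{v\cdot q+\pi|v|^2/2}.$$
Let $h(q)=\max_{v\in\Delta}v\cdot q$. Then $Q_0(\psi,\psi)$ is comparable to $\int e^{h(q)}|\langle\psi,\phi_q\rangle|^2dq$, which proves the first claim.

For each vertex $m$ we have $|\langle\psi,\phi_q\rangle|\le\|W(m/2)\psi\|\,\|W(-m/2)\phi_q\|$. So an orthonormal basis $\psi_n$ of $\cD$ satisfies $\sum_n|\langle\psi_n,\phi_q\rangle|^2\le Ce^{-h(q)}$. Hence $\Tr K_j\le C\int e^{m^j\cdot q-h(q)}dq<\infty$.

Since $|\langle\phi_q,\phi_{q'}\rangle|$ is a Gaussian in $q-q'$, Young's inequality with exponential weights shows that $\int_{|q|\le R}\langle\psi,\phi_q\rangle\phi_q\,dq/4\pi^2\to\psi$ in $\cD$. This gives the density.

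(ii) Write the operator as $B+sK_j$, where $B$ is self-adjoint and $K_j$ is positive and injective. It is invertible for nonreal $s$. At a real $s$, the compression of $K_j$ to the kernel is positive definite, and the Schur complement formula gives the order of the zero. Finally, $\Xi(s+i)=\Xi(i)\det(I+s(B+iK_j)^{-1}K_j)$. Such Fredholm determinants satisfy both bounds of Lemma \ref{had}, see \cite[Chapter 3]{Si}.
\end{proof}

Next we express the boundary conditions on the curve. Let $\nu\in\Z^2$ be primitive. Along the line $(x,y)=\nu u+(x_0,y_0)$, a flat section of $\cL$ is $\exp\frac{i}{2\pi}(\frac12\nu_1\nu_2u^2+\nu_2x_0u)$. Its holonomy under $u\mapsto u+2\pi i$ is therefore $(-1)^{\nu_1\nu_2}X^{-\nu_2}Y^{\nu_1}$.

Now let $\nu$ be the outer normal of an edge, so that $e=(-\nu_2,\nu_1)$ and $\nu_1\ne0$. Let $d=m\cdot\nu$ for $m$ on this edge. By (\ref{edge}), the puncture $p$ attached to $w$ is given by $(-1)^{d+\nu_1\nu_2}X^{-\nu_2}Y^{\nu_1}=-w$. Near $p$ there is a coordinate $\zeta=e^{-u}$ with
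$$x=\nu_1u,\qquad y=\nu_2u+y_0+O(\zeta),\qquad \omega=(\text{unit})\,\zeta^{d-1}d\zeta .$$
There $\cL$ has a flat section $f_0=e^{i\nu_1\nu_2u^2/4\pi}(1+o(1))$. Letting $\re u\to\infty$, we find that its holonomy under $u\mapsto u+2\pi i$ is
\begin{equation}\label{hol}
(-1)^{d+1}w .
\end{equation}
Hence
$$f_0\zeta^\beta,\qquad \beta=\frac{\Log w}{2\pi i}+\frac{1-d}2,$$
is a single-valued section. We extend $\cL|_{C^\circ}$ to a line bundle $N$ on $C$ by taking these sections as frames at the punctures. The construction is holomorphic in the coefficients and applies to singular $C$ as well.

When $C$ is smooth, the flat section $f_0/\sqrt\omega$ of $N\otimes S^{-1}$ is $\zeta^{\xi_i/2\pi i}$ times a frame at $p_i$. Since $\sum\xi_i=0$, we get $\deg N=g-1$.

\begin{lem}\label{ker}
For every $\kappa$, the formula
\begin{equation}\label{res}
\psi(x)=\sum_{Y\in\C^*:\,P(e^x,Y)=0}\operatorname{Res}\frac{f\,dY}{YP}
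\end{equation}
defines an isomorphism from $H^0(C,N)$ onto $\ker Q_\kappa$.
\end{lem}

\begin{proof}
Write $P=\sum_{k=k_-}^{k_+}\alpha_k(X)Y^k$. The coefficients $\alpha_{k_\pm}$ are monomials, because no edge is horizontal. Put $G_k(x)=\alpha_k(e^x)\psi(x-2\pi ik)$. The pointwise form of (\ref{eq}) is $\sum G_k=0$.

{\it Step 1. Entire solutions correspond to holomorphic sections of $\cL$ on $C^\circ$.}
For a solution $\psi$, the rule $Y^k\mapsto\psi(x-2\pi ik)$ is a linear functional on $\C[Y^{\pm1}]/(P(e^x,Y))$. The residue pairing on this algebra is perfect. So the algebra has a unique element $f$ with
\begin{equation}\label{shift}
\psi(x-2\pi ik)=\sum\operatorname{Res}\frac{Y^kf\,dY}{YP}\qquad(k\in\Z).
\end{equation}
In a basis of consecutive powers of $Y$, the matrix of the pairing is invertible over $\C[X^{\pm1}]$. Thus $f$ is a finite combination of shifts of $\psi$ with Laurent polynomial coefficients. Uniqueness gives $f(x-2\pi i,y)=Yf(x,y)$. Conversely, for any section $f$ the function (\ref{res}) is entire and satisfies (\ref{shift}), so it is a solution.

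{\it Step 2. The space $\ker Q_\kappa$ consists of the entire solutions that lie in $\cD$ and grow at most exponentially in each horizontal strip.}
Let $H$ be holomorphic in a wide horizontal strip, with sufficiently fast exponential decay, and let $\phi(x)=\overline{H(\bar x)}$. For $\psi\in\cD$,
\begin{equation}\label{weak}
Q_\kappa(\psi,\phi)=\sum_mc_m\langle\psi,W(m)\phi\rangle=\sum_k\int_{\im x=2\pi k}G_kH\,dx .
\end{equation}
For a solution of the stated kind, move all the contours to $\R$. The density in Lemma \ref{op} then gives $\psi\in\ker Q_\kappa$.

Conversely, let $\psi\in\ker Q_\kappa$. Take $H=\chi e^{i\lambda x}$ with $\lambda\in\R$ and $\chi=\cosh(x/M)^{-M'}$. Here $M$ is large compared with all strips under consideration, and $M'$ is sufficiently large. Denote the integrals in (\ref{weak}) by $\widehat G_k(\lambda)$, so that $\sum\widehat G_k=0$. By the Paley--Wiener theorem, $\chi G_k$ extends in the Hardy class $H^2$ from its own line to the line $\im x=\eta$ if and only if $e^{\eta\lambda}\widehat G_k\in L^2$.

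Suppose that $\chi\psi$ extends in $H^2$ to $|\im x|\le2\pi l$ for all large $M'$. For $l=0$ this just means $\chi\psi\in L^2$. Put $\eta=2\pi(k_+-l-1)$. Then $e^{\eta\lambda}\widehat G_k\in L^2(-\infty,0)$ for every $k<k_+$. The relation $\sum\widehat G_k=0$ gives the same for $k=k_+$, and for this $k$ the condition on $(0,\infty)$ is automatic. Since $\alpha_{k_+}$ is a monomial, $\psi$ extends down to $\im x=-2\pi(l+1)$ with a bound of the same kind. The term $k_-$ gives the upward extension.

By induction, $\psi$ is entire and exponentially bounded in strips. Moving the contours now gives $\sum G_k=0$.

{\it Step 3. The condition $\psi\in\cD$.}
By Step 1, exponential growth of $\psi$ in strips is equivalent to $f$ being a meromorphic section of $N$. Suppose that $f$ has finite order $n$ at a puncture $p$. As $\re x/\nu_1\to+\infty$, exactly $|\nu_1|$ roots $Y_l$ approach $p$. They satisfy $Y_l=(\eta_l+o(1))e^{\nu_2x/\nu_1}$ with distinct $\eta_l\neq0$. The term $f/\partial_yP$ of (\ref{res}) at $Y_l$ equals $(C_l+o(1))E_p(x)$, uniformly in horizontal half-strips, where $C_l\ne0$ and
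$$E_p(x)=\exp\Big(\frac{i\nu_2x^2}{4\pi\nu_1}-\frac{(d+\beta+n)x}{\nu_1}\Big).$$

These terms do not cancel. Indeed, (\ref{shift}) also holds for the partial sum over the $Y_l$, and $|E_p(x-2\pi ik)|\asymp|e^{k\nu_2x/\nu_1}E_p(x)|$. So $\sum C_l=0$ would imply $\sum C_l\eta_l^k=0$ for all $k$, which is impossible.

For real $x$ with $x/\nu_1\to+\infty$,
$$|e^{v_1x}E_p(x-2\pi iv_2)|\asymp\exp\big((v\cdot\nu-d-\re\beta-n)\,x/\nu_1\big).$$
The maximum of $v\cdot\nu-d-\re\beta-n$ over $v\in\Delta/2$ is $-\frac12-\frac{\arg w}{2\pi}-n$. Since $|\arg w|<\pi$, it is negative for $n\ge0$ and positive for $n<0$. If $f$ is holomorphic on $C$, then (\ref{dom}) shows that $\psi\in\cD$.

If $f$ has a pole at $p$, choose $v\in\Delta/2$ with $v\cdot\nu=d/2$. On the corresponding half-line, $W(v)\psi$ is a finite sum of terms $(C+o(1))e^{i\lambda x^2+\lambda'x}$, one for each contributing puncture, with $C\neq0$ and $\lambda$ real. At least one of them grows. The pairs $(\lambda,\lambda')$ are distinct: different edges on the same side of $\Delta$ have different slopes, and punctures on the same edge have different $e^{2\pi i\beta}$. The terms of fastest growth are therefore orthogonal in the mean. So $W(v)\psi\notin L^2$, and $\psi\notin\cD$.
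\end{proof}

For curves of genus one, sums like (\ref{res}) appear in \cite{MZ,KS,DKS}.

We now fix $j$ and work on a line $s=\kappa_j\in\C$, all other coefficients being real. Call the line {\it general} if the restriction of $\Disc$ to it has maximal degree and simple roots, and every singular curve on it is irreducible with one node.

This holds when the other coefficients lie in a nonempty Zariski open set. Indeed, $\Disc$ is irreducible, and a generic singular curve has exactly one node \cite[Chapter 1]{GKZ}. If this node separated $C$, then $\Delta$ would be a Minkowski sum of two lattice polygons, possibly segments, with normalized mixed area $1$. By Minkowski's inequality, $\Delta$ would then have lattice width one or be twice a unimodular triangle. Both cases contradict $g\ge1$.

Near a point $s_0$ of a general line, let $D$ be a large multiple of a generic fibre $\{X=X_0\}$. Then $H^1(C,N(D))=0$. Taking polar parts defines a square matrix, holomorphic in $s$,
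$$\mathcal M(s):H^0(C,N(D))\longrightarrow N(D)|_D,\qquad \ker\mathcal M(s)=H^0(C,N).$$

\begin{lem}\label{mult}
The functions $\det\mathcal M$ and $\Xi$ vanish to the same order at $s_0$.
\end{lem}

\begin{proof}
By Lemmas \ref{op} and \ref{ker}, the order of $\Xi$ is $\dim\ker\mathcal M(s_0)$, and we may assume that $s_0$ is real. Suppose that the order of $\det\mathcal M$ is larger. The Smith normal form then gives a holomorphic family $f_s\in H^0(C,N(D))$ with $f_{s_0}\ne0$ and $\mathcal M(s)f_s=O((s-s_0)^2)$.

Define $\psi_s$ by (\ref{res}). It solves the difference equation, and its polar parts at $e^x=X_0$ are $O((s-s_0)^2)$. So $\psi=\psi_{s_0}\neq0$ and $\dot\psi=\partial_s\psi_s|_{s_0}$ are entire. The upper bounds of Step 3 are uniform in $s$, because $\beta$ does not depend on $s$. By Cauchy's estimate they hold for $\dot\psi$, and hence $\dot\psi\in\cD$.

Differentiate the equation in $s$, and apply (\ref{weak}) and density. This gives
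$$Q_\kappa(\dot\psi,\phi)+\langle W(m^j/2)\psi,W(m^j/2)\phi\rangle=0\qquad(\phi\in\cD).$$
Take $\phi=\psi$. The first term vanishes, since $Q_\kappa$ is Hermitian and $\psi\in\ker Q_\kappa$. Hence $\psi=0$, a contradiction.
\end{proof}

We turn to the right side of (\ref{hill}). Put
$$Z=\Disc^{-1/8}\det(\partial a/\partial\kappa)^{-1/2}e^\Phi\theta(z,\tau).$$
Let $\varrho\in H^1(C^\circ,\C)$ have the periods $a_j,b_j$ on $A_j,B_j$ and the period $\xi_i$ around $p_i$. The curvature of $\cL$ is $dx\wedge dy/2\pi i$. By Stokes' theorem, the derivative of $\varrho$ in a direction $\delta P$ is the class of $\pm\delta P\,\omega/2\pi i$.

By adjunction, $\delta P\mapsto\delta P\,\omega$ identifies $\C^{\Delta\cap\Z^2}/\C P$ with the space of differentials having at most simple poles at the $p_i$. The interior monomials give the holomorphic differentials. A differential is determined by its $A$-periods and residues. It follows that $t$ is a coordinate system, that $\partial a/\partial\kappa$ is invertible, and that $\partial b/\partial a=\tau$ is the period matrix. Since $\tau$ is symmetric, $F$ exists, and it is unique up to a function of $\xi$.

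Let $\mathsf E=\sum t_k\partial/\partial t_k$. The differential $\Omega$ representing $\mathsf E\varrho$ has the same $A$-periods and residues as $\varrho$. Multiply a flat section of $N\otimes S^{-1}$ by $e^{-\int\Omega}$. The product has no zeros or poles on $C$, and its multipliers are $1$ on $A_j$ and $e^{2\pi iz_j}$ on $B_j$. Thus $\pm z$ is the point of the Jacobian defined by $N\otimes S^{-1}$.

By Riemann's theorem, $\theta$ is a local equation for the determinantal divisor of bundles of degree $g-1$ that have a section \cite[Chapters I and IV]{ACGH}. So, wherever $C$ is smooth,
\begin{equation}\label{unit}
\theta(z,\tau)=(\text{unit})\cdot\det\mathcal M .
\end{equation}

The next lemma is a modular invariance of the kind found by Eynard and Mari\~no \cite{EM}.

\begin{lem}\label{mod}
Changing the cycles, the branches or $F$ multiplies $Z$ by a nonzero factor independent of $\kappa$.
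\end{lem}

\begin{proof}
Such a change tensors $S$ with a bundle of order at most two. So it adds to $\varrho$ a constant class in $H^1(C,\pi i\Z)$. Let $V,V',V''$ be vector fields with constant $\xi$-components, those of $V$ being zero. Then
\begin{equation}\label{yuk}
2\pi i\,F'''(V,V',V'')=\int_CV\varrho\wedge V'V''\varrho .
\end{equation}
For the coordinate fields of $t$ this is Riemann's bilinear relation. For other fields, $V'V''\varrho$ acquires an additional holomorphic class, which pairs to zero with $V\varrho$. Hence the left side of (\ref{yuk}) does not depend on the choices.

Let $U$ be the maximum of $\re T$ on $i\R^g\times\{0\}$. Then $U=\re\Phi+\pi\im z\cdot(\im\tau)^{-1}\im z$. The maximum is attained at $t-V$, where the tangent vector $V$ is characterized by $\varrho-V\varrho\in H^1(C,i\R)$. This condition does not depend on the choices either. Differentiating the maximum gives $dU=\frac12\re F'''(V,V,\cdot)$. So, as a function of $\kappa$, $U$ is well defined up to a constant. Now
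$$|Z|=e^U\,\|\theta\|\,|\Disc|^{-1/8}\Big(\Big|\det\frac{\partial a}{\partial\kappa}\Big|^2\det\im\tau\Big)^{-1/4},$$
where $\|\theta\|=(\det\im\tau)^{1/4}e^{-\pi\im z\cdot(\im\tau)^{-1}\im z}|\theta(z,\tau)|$ depends only on $C$ and $N$ \cite{Fa}. The last bracket is the Gram determinant of the holomorphic forms $\partial\varrho/\partial\kappa_l$. Therefore two determinations of $Z$ have proportional moduli. Being holomorphic, they are proportional.
\end{proof}

We shall use the topological description of $S$ \cite{Jo}. Let $\mathfrak q$ be the quadratic refinement of the intersection form modulo $2$ with $\mathfrak q(A_j)=\mathfrak q(B_j)=0$. Let $\zeta$ be a coordinate on an annulus around a simple closed curve. Then $\sqrt{d\zeta}$ is a single-valued section of $S$ exactly when $\mathfrak q$ vanishes on that curve.

\begin{lem}\label{entire}
On a general line, $Z$ continues to an entire function with the same zeros as $\Xi$, counted with multiplicity.
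\end{lem}

\begin{proof}
Consider a nodal curve on the line, at $s=s_0$. By Lemma \ref{mod}, we may take $A_1$ to be the vanishing cycle and let only $B_1$ pass through the neck. The functions $t$ are still holomorphic coordinates at this point, and $\partial a/\partial\kappa$ is still invertible, by the argument above applied to the dualizing sheaf.

On the discriminant, $\cL$ has trivial holonomy along $A_1$. Also $\omega$ is a unit times $d\zeta/\zeta$ on each branch at the node, so $\sqrt\omega$ changes sign along $A_1$. Thus $e^{a_1}=-1$ there. We may therefore take $\varepsilon=a_1-\pi i$ as a local equation of the discriminant.

All the periods $\partial b_l/\partial t_k$ are holomorphic, except that $\tau_{11}=\frac1{2\pi i}\log\varepsilon+\text{holomorphic}$ \cite[Chapter III]{Fay}. Hence $F=-\frac1{8\pi^2}\varepsilon^2\log\varepsilon+\text{holomorphic}$, and
$$T(2\pi in,0)=\tfrac12\big(n_1-\tfrac12\big)^2\log\varepsilon+\text{holomorphic}.$$
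The number $\frac12(n_1-\frac12)^2-\frac18$ is a nonnegative integer, and it vanishes for $n_1=0,1$. So $\varepsilon^{-1/8}e^\Phi\theta(z+z',\tau)$ is holomorphic in $(s,z')$ near $(s_0,0)$. At $s=s_0$ it is a nonzero Fourier series in $z'$.

The shift by $z'$ is realized by twisting $N$ with a divisor of degree zero supported away from the node. This gives a matrix $\mathcal M(s,z')$. A generic line bundle of degree $g-1$ on an irreducible nodal curve has no sections, so $\det\mathcal M(s_0,\cdot)\not\equiv0$.

By (\ref{unit}), these two functions of $(s,z')$ have the same divisor away from $s=s_0$, and neither divisor contains $\{s=s_0\}$. Their ratio is therefore a unit. Setting $z'=0$, we see that $Z$ is a unit times $\det\mathcal M$ at $s_0$ too.

In particular, $Z$ has trivial monodromy around each root of $\Disc$, so it is entire. Lemma \ref{mult} identifies its zeros.
\end{proof}

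\begin{lem}\label{growth}
On a general line, $\log|Z|\le(\log|s|)^{C}$ for large $|s|$.
\end{lem}

\begin{proof}
Put $s=e^\sigma$, and let the other coefficients vary in a small complex polydisc. The curve is smooth for $\sigma$ in a right half-plane, and we continue all the data to that half-plane. Call a function {\it tame} if it is $O(|\sigma|^C)$ at infinity in each closed sector of the open right half-plane, locally uniformly in the polydisc. By Cauchy's estimate, derivatives of tame holomorphic functions are tame.

For real $v\neq0$, the function $v\cdot\tau v$ takes values in the upper half-plane. The Schwarz lemma shows that $\tau$ and $(\im\tau)^{-1}$ are tame.

Next we show that the periods of $\varrho$ are tame. Write the curve as $P_0=s$, where the Newton polygon of $P_0$ is $\Delta-m^j$. On the torus $(\re x,\re y)=q$, the function $P_0$ is a trigonometric polynomial of bounded degree, and one of its coefficients has modulus at least $ce^{\delta|q|}$. By Remez's inequality, the part of this torus where $|P_0|\le\rho$ has measure at most $C(\rho e^{-\delta|q|})^{\delta'}$, with $\delta,\delta'>0$. So the set $\{|P_0|\le\rho\}$ has Haar measure $O(\log^2\rho)$.

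By the coarea formula, this measure is a constant times $\int_{|s|\le\rho}\|\partial_s\varrho\|^2d^2s$, where $\|\cdot\|$ is the $L^2$ norm of a holomorphic form. Hence the integral of $\|\partial_\sigma\varrho\|^2=\overline{\partial_\sigma a}\cdot(\im\tau)\,\partial_\sigma a$ over the unit disc centred at $\sigma$ is $O(|\sigma|^2)$. The mean value inequality shows that $\partial_\sigma a$ is tame. So are $\partial_\sigma b=\tau\partial_\sigma a$ and, by integration, $a$ and $b$.

Fix one vertex coefficient and use $(\kappa,\xi)$ as coordinates. Let $\mathsf D$ be the constant vector field in the $\xi$-directions whose components are the masses of our line. Along the line, $\mathsf E=\mathsf D+\sum h_l\,\partial/\partial a_l$ with $h=a-\mathsf Da$. Therefore $2\pi iz=b-\mathsf Db-\tau h$. Since $\partial_\sigma\Phi=\frac12F'''(\mathsf E,\mathsf E,\partial_\sigma)$, formula (\ref{yuk}) gives
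$$4\pi i\,\partial_\sigma\Phi=\int_C\partial_\sigma\varrho\wedge\mathsf D^2\varrho+2h\cdot(\mathsf D\partial_\sigma b-\tau\,\mathsf D\partial_\sigma a)+h\cdot(\partial_\sigma\tau)h .$$
Thus $z$ and $\Phi$ are tame along the line. Estimating the series term by term gives a tame upper bound for $\log|\theta(z,\tau)|$.

Finally, $\det(\partial a/\partial\kappa)$ is tame and has no zeros. So $C\log|\sigma|-\log|\det(\partial a/\partial\kappa)|$ is positive and harmonic far out in a sector. By Harnack's inequality it grows at most polynomially in the half-strip $|\im\sigma|\le\pi$. This half-strip covers all large $s$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.}
By Lemmas \ref{op}, \ref{entire} and \ref{growth}, on a general line both $\Xi(s+i)$ and $Z(s+i)$ satisfy the hypotheses of Lemma \ref{had}, with the same zeros. They are therefore proportional, and
\begin{equation}\label{wr}
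Z\,\partial_{\kappa_j}\Xi=\Xi\,\partial_{\kappa_j}Z
\end{equation}
on that line. By Lemma \ref{mod}, this identity does not depend on the determination of $Z$. For generic boundary coefficients, it extends by analytic continuation to all $\kappa$ with $\Disc\neq0$. This holds for each $j$.

The forms $Q_0$ for nearby boundary coefficients are equivalent and vary continuously in norm. So $\Xi$ is continuous in these coefficients, locally uniformly in $\kappa$. The same is true of $Z$ near a smooth curve. Hence (\ref{wr}) holds for all the boundary coefficients allowed in Section 1.

By Lemma \ref{ker} and Riemann's theorem, $Z$ and $\Xi$ have the same zero set, and $\Xi\not\equiv0$. So $\Xi/Z$ is a nonzero constant. \hfill$\Box$

\section{Trace formula for quantum mirror curves}

Theorem \ref{trace} follows by expanding both sides of (\ref{hill}) in $\kappa_j$. Let $e_j$ be the $j$-th basis vector of $\C^g$. For small $s$, the expansion of a Fredholm determinant \cite[Chapter 5]{Si} gives
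$$\log\frac{\Xi(\kappa+se_j)}{\Xi(\kappa)}=\log\det(I+sR_j)=\sum_{n\ge1}\frac{(-1)^{n+1}}{n}s^n\Tr R_j^{\,n}.$$
Thus $\Tr R_j^{\,n+1}=\frac{(-1)^n}{n!}\partial_{\kappa_j}^{n+1}\log\Xi$ for $n\ge0$.

On the other side, differentiate the Taylor polynomial with respect to its centre $t$, keeping $\gamma$ fixed. The terms of lower order cancel, leaving
$$\frac{\partial T(\gamma)}{\partial\kappa_j}=\frac12\sum_{k,l}\frac{\partial F_{kl}}{\partial\kappa_j}(\gamma_k-t_k)(\gamma_l-t_l).$$
Inserting this in the logarithmic derivative of (\ref{hill}), and using (\ref{T}), proves the theorem.

When $g=1$ we have $\Tr R_1^{\,n}=\sum_k(\lambda_k+\kappa)^{-n}$. So all these sums are expressed through periods of the classical curve.

\section{Examples}

We first treat the large radius region and prove Corollary \ref{large}. For large $R$ and arbitrary arguments of the $\kappa_j$, the curve $C^\circ$ is smooth. It is glued from one pair of pants for each triangle, with a neck for each interior edge $[m,m']$ of the triangulation \cite{Mi}. The neck is close to the cylinder defined by the two corresponding terms of $P$.

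Choose a forest of edges that joins each interior lattice point to the boundary by a unique path. Let $A_j$ go around the neck of the first edge $[m^j,m]$ on the path from $m^j$. These $g$ disjoint circles do not separate $C$, so they extend to a symplectic basis.

The computation leading to (\ref{hol}) applies to each cylinder, with $\nu$ normal to the edge and $d=m\cdot\nu$. For a suitable orientation, $\cL$ has holonomy $(-1)^{d+1}(\kappa_j/c_m)(1+o(1))$ along $A_j$. Since $\mathfrak q(A_j)=0$, the holonomy of $\sqrt\omega$ is $(-1)^{d-1}$. So we may take $a_j=\mu_j-\log c_m+o(1)$.

Now continue all the data along $\mu\mapsto\mu+2\pi in$. The cycles $A_j$ are preserved, and $a$ becomes $a+2\pi in'$, where $n\mapsto n'$ is an automorphism of $\Z^g$. Up to loops around punctures, $B_j$ becomes $B_j+\sum_l\Lambda_{jl}A_l$, with $\Lambda$ integral and symmetric. The value of $\mathfrak q$ on this cycle is $\Lambda_{jj}$ modulo $2$, which determines the change of $S$. Hence $b$ becomes
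$$b+\Lambda a+\ell(\xi)+\pi i\delta,$$
where $\ell$ is linear and the $\delta_j$ are integers congruent to $\Lambda_{jj}$ modulo $2$. Up to a function of $\xi$, the continued prepotential at $t+(2\pi in',0)$ is therefore
$$F(t)+\frac1{2\pi i}\Big(\frac12a\cdot\Lambda a+a\cdot\ell(\xi)+\pi i\,\delta\cdot a\Big).$$

The added polynomial is quadratic, so it equals its own Taylor polynomial. On $\Gamma$ it takes values in $2\pi i\Z$. Consequently, in the series for $Z$ given by (\ref{T}), continuation sends the term indexed by $\gamma$ to the term indexed by $\gamma-(2\pi in',0)$, times a constant independent of $\gamma$. This constant is $1$, because $\Xi=e^AZ$ is single-valued and not identically zero. The term $\gamma=0$ of $\Xi$ is $e^{J(\mu)}$, and Corollary \ref{large} follows.

\medskip
We end with local $\mathbb P^2$. Here $P=X+Y-X^{-1}Y^{-1}+\kappa$, all the masses vanish, and $\Disc=\kappa^3-27$ up to sign. The derivatives $a',b'$ in $\kappa$ solve the classical Picard--Fuchs equation $((\kappa^3-27)\varpi')'+\kappa\varpi=0$. The period of Corollary \ref{large} is
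$$a=\mu-\sum_{k\ge1}\frac{(3k-1)!}{(k!)^3}e^{-3k\mu}.$$
Each of the three necks has conformal modulus asymptotic to $3\mu/2\pi$ as $\mu\to+\infty$, so $\tau\sim9i\mu/2\pi$. The Wronskian of the Picard--Fuchs equation then gives $\tau'=9i/(2\pi(\kappa^3-27)a'^2)$. Since $\Phi'=a^2\tau'/4\pi i$, we obtain
\begin{align*}
J&=A+\frac9{8\pi^2}\int\frac{a^2\,d\kappa}{(\kappa^3-27)\,a'^2}-\frac12\log a'-\frac18\log(\kappa^3-27)\\
&=\frac{3\mu^3}{8\pi^2}+\frac\mu8+A+\Big(\frac38-\frac{45\mu^2+18\mu+6}{8\pi^2}\Big)e^{-3\mu}+O(\mu^2e^{-6\mu}).
\end{align*}
This is the grand potential of \cite{GHM}. By analytic continuation, $\Xi=\sum_ne^{J(\mu+2\pi in)}$ for all $|\kappa|>3$.

By Jensen's inequality and the inequality of the means, every eigenvalue of $e^x+e^p+e^{-x-p}$ exceeds $3$. So put $\kappa=-e^E<-3$. The curve is then smooth and $\deg N=0$, and Lemma \ref{ker} shows that the eigenvalues are simple.

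A theta series in one variable vanishes exactly when two consecutive terms are opposite. The logarithms of the moduli of its terms form a strictly concave sequence, so at most one consecutive pair has equal moduli. Since $J-A$ is real for real $\mu>\log 3$, that pair is $e^{J(E\pm\pi i)}$. This proves (\ref{quant}).

\begin{thebibliography}{99}
\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, {\it Geometry of Algebraic Curves I}, Springer, 1985.
\bibitem{BGT} G. Bonelli, A. Grassi, A. Tanzini, Seiberg--Witten theory as a Fermi gas, Lett. Math. Phys. 107 (2017).
\bibitem{CGM} S. Codesido, A. Grassi, M. Mari\~no, Spectral theory and mirror curves of higher genus, Ann. Henri Poincar\'e 18 (2017).
\bibitem{De} P. Deligne, Le symbole mod\'er\'e, Publ. Math. IH\'ES 73 (1991).
\bibitem{DKS} C. Doran, M. Kerr, S. Sinha Babu, $K_2$ and quantum curves, arXiv:2110.08482.
\bibitem{EM} B. Eynard, M. Mari\~no, A holomorphic and background independent partition function for matrix models and topological strings, J. Geom. Phys. 61 (2011).
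\bibitem{Fa} G. Faltings, Calculus on arithmetic surfaces, Ann. of Math. 119 (1984).
\bibitem{Fay} J. Fay, {\it Theta Functions on Riemann Surfaces}, Lecture Notes in Math. 352, Springer, 1973.
\bibitem{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, {\it Discriminants, Resultants, and Multidimensional Determinants}, Birkh\"auser, 1994.
\bibitem{GHM} A. Grassi, Y. Hatsuda, M. Mari\~no, Topological strings from quantum mechanics, Ann. Henri Poincar\'e 17 (2016).
\bibitem{HW} X. Hu, P. Wang, Eigenvalue problem of Sturm--Liouville systems with separated boundary conditions, arXiv preprint, April 2015.
\bibitem{Jo} D. Johnson, Spin structures and quadratic forms on surfaces, J. London Math. Soc. 22 (1980).
\bibitem{KM} R. Kashaev, M. Mari\~no, Operators from mirror curves and the quantum dilogarithm, Comm. Math. Phys. 346 (2016).
\bibitem{KS} R. Kashaev, S. Sergeev, Spectral equations for the modular oscillator, Rev. Math. Phys. 30 (2018).
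\bibitem{LST} A. Laptev, L. Schimmer, L. Takhtajan, Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves, Geom. Funct. Anal. 26 (2016).
\bibitem{MZ} M. Mari\~no, S. Zakany, Exact eigenfunctions and the open topological string, J. Phys. A 50 (2017).
\bibitem{Mi} G. Mikhalkin, Decomposition into pairs-of-pants for complex algebraic hypersurfaces, Topology 43 (2004).
\bibitem{Si} B. Simon, {\it Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.
\end{thebibliography}

\end{document}
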